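\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\M}{\mathcal M}
\newcommand{\Diff}{\operatorname{Diff}^{\partial}}
\newcommand{\BDiff}{\operatorname{BDiff}^{\partial}}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\Lk}{Lk}
\DeclareMathOperator{\holim}{holim}

\title[Homological stability for all products of spheres]{Homological Stability for Connected Sums with Arbitrary Products of Spheres}
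\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that moduli spaces of simply connected manifolds are homologically stable under connected sum with $S^p\times S^q$ for all $2\le p<q$. The stable range has slope $1/c$, where $c=\lfloor (p+q-2)/(p-1)\rfloor$. Unless $q\equiv 1,2 \pmod{p-1}$, our range of surjectivity is exactly optimal, so the familiar slope $1/2$ is false in general. For $p=1$ stability fails in degree one.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Statement of Main Results}
Let $M$ be a compact smooth manifold of dimension $m=p+q$ with non-empty boundary. We write $\Diff(M)$ for its group of diffeomorphisms equal to the identity near $\partial M$. Put $W=S^p\times S^q\setminus \Int D^m$ and let $W^g$ be the $g$-fold boundary connected sum of $W$. The \emph{rank} $r(M)$ is the largest $g$ for which $W^g$ embeds in $M$. Since $M\natural W\cong M\#(S^p\times S^q)$, extension by the identity gives the stabilization map
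\[
s:\BDiff(M)\longrightarrow \BDiff(M\natural W).
\]
Any component of $\partial M$ may be used to form the sum.

For $p=q\ge3$ and $M$ simply connected, Galatius and Randal-Williams \cite{GRW} showed that $s$ is a homology isomorphism in degrees $2k\le r(M)-3$. Perlmutter \cite{P} treated the case where $p<q<2p-2$ and $M$ is $(q-p+2)$-connected. He obtained an isomorphism for $2k\le r(M)-3-d$ and an epimorphism for $2k\le r(M)-1-d$, where $d$ is the minimal number of generators of $\pi_q(S^p)$. Krannich \cite{Kr} extended these theorems to twisted coefficients, and Grey \cite{Gr} proved rational stability for block diffeomorphisms in a similar range of dimensions. For $S^2\times S^3$, Jin \cite{J} recently computed the abelianized mapping class groups of the iterated connected sums, and noted that homological stability in dimension five was open.

We remove the upper bound on $q$, the term $d$, and all connectivity hypotheses beyond simple connectivity. For $2\le p<q$, define integers $c\ge2$ and $\rho$ by
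\[
m-2=c\,(p-1)+\rho,\qquad 0\le\rho<p-1 .
\]

\begin{theorem}\label{main}
Let $2\le p<q$ and let $M$ be simply connected. Let $(R,\gamma)$ be either $(\Z,c)$ or $(\Z[\frac12],\max\{2,c/2\})$. Then
\[
H_k\big(\BDiff(M\natural W),\BDiff(M);R\big)=0\qquad\text{whenever }\gamma k<r(M)+1.
\]
In particular, on $H_k(-;\Z)$ the map $s_*$ is an epimorphism if $ck\le r(M)$ and an isomorphism if $c(k+1)\le r(M)$.
\end{theorem}

The case $c=2$ contains the theorem of \cite{P}, with a better range.

\begin{corollary}
Let $2\le p<q\le 2p-2$ and let $M$ be simply connected. Then $s_*$ is an epimorphism for $2k\le r(M)$ and an isomorphism for $2k\le r(M)-2$. With $\Z[\frac12]$ coefficients the same holds for $2\le p<q\le 4p-4$.
\end{corollary}

One might hope for slope $1/2$ for all $p$ and $q$. This is false.

\begin{theorem}\label{sharp}
Let $2\le p<q$. Put $t=c$ if $\rho\ge2$. Otherwise put $t=\lfloor (m-2-2p)/(p-1)\rfloor$, which is at least $c-4$, and assume $t\ge1$. Let $k\ge1$.
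\begin{enumerate}
\item[(i)] There is a simply connected $M$ with $r(M)\ge tk-1$ for which $s_*$ is not surjective on $H_k(-;\Z)$.
\item[(ii)] If $tk$ is even, there is a simply connected $M$ with $r(M)\ge tk/2-1$ for which $s_*$ is not surjective on $H_k(-;\Q)$.
\end{enumerate}
\end{theorem}

Suppose $\rho\ge2$, that is, $q\not\equiv1,2\pmod{p-1}$. Then the integral vanishing range of Theorem \ref{main} cannot be improved by even one, in any positive degree. The same holds for the $\Z[\frac12]$ range when $c\ge4$ and $ck$ is even. The manifolds in Theorem \ref{sharp} depend on $k$, but the phenomenon also occurs for the manifolds $W^g$ themselves.

\begin{theorem}\label{sharpW}
Suppose $\rho=0$ and $c\ge9$ is odd; for example, $p=2$ and $q\ge9$ is odd. For infinitely many $k$ the map $H_k(\BDiff(W^g);\Q)\to H_k(\BDiff(W^{g+1});\Q)$ is not surjective when $g+1=ck/2$.
\end{theorem}

The hypothesis $p\ge2$ is necessary.

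\begin{theorem}\label{pone}
Let $p=1$ and $q\ge3$. There is a simply connected $M_0$ such that $H_1(\BDiff(M_0\natural W^{g-1});\Q)\to H_1(\BDiff(M_0\natural W^{g});\Q)$ is not surjective for any $g\ge1$.
\end{theorem}

We also strengthen the cancellation theorem of \cite{P}, which requires rank at least $3+d$.

\begin{theorem}\label{cancel}
Let $2\le p<q$, let $M$ be simply connected with $r(M)\ge1$, and let $\partial M'=\partial M$. If $M'\natural W\cong M\natural W$ relative to the boundary, then $M'\cong M$ relative to the boundary.
\end{theorem}

We do not determine the exact integral range when $\rho\le1$; there the optimal constant in place of $c$ lies between $c-4$ and $c$. We also do not prove Theorem \ref{main} for manifolds that are not simply connected.

\subsection{Ideas behind the proof}
The proofs in \cite{GRW,P} lift algebraic data to disjoint embedded copies of $W$. For large $q$ there are higher obstructions to making $q$-spheres disjoint, of the same nature as Milnor's invariants of links. We do not try to remove them. Instead we bound the number of copies of $W$ that a homology class of given degree can involve.

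We show that the $n$-cube $T\mapsto\BDiff(M_0\natural W^T)$ is homologically cocartesian below degree $n/\gamma$. A filtration in the spirit of Quillen's fibre lemma \cite{Q} separates this into two estimates. The first concerns a version of Charney's complex of split unimodular sequences \cite{Ch}, and follows from the inductive method of \cite{GRW} (Section \ref{sec:L}). The second concerns the subgroups that fix the algebraic data (Section \ref{sec:local}). To prove it we pass from a disc to $W$ through $S^p\times D^q$. This inserts string links of $(q-1)$-discs, to which the multiple disjunction theorem of Goodwillie and Klein \cite{GK} applies.

Embedding calculus was applied to Torelli groups by Kupers and Randal-Williams \cite{KRW}. The ratio $(m-2)/(p-1)$ also appears in Buryak's bound \cite{Bu} for the rational representation stability of string links in Euclidean space. Our unstable classes (Section \ref{sec:unstable}) are built from the barbell diffeomorphisms of Budney and Gabai \cite{BG}. They are detected by analogues of the Johnson homomorphism; compare the Lie algebras of derivations in \cite{BM}.

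\section{Cubes and Simplicial Complexes}

For a cube $X$ of chain complexes, indexed covariantly by the subsets of a finite set $S$, let $\Tot X=\bigoplus_{T\subset S}X(S\setminus T)[|T|]$ be its total cofibre. We write $C\ge x$ if the homology of the complex $C$ vanishes in degrees less than $x$.

We use the language of \cite{G} for cubes of spaces. If a cube is $k$-cocartesian, then the total cofibre of its chains is $\ge k+1$, for any local coefficients on the terminal space. A map of cubes $X\to Y$, viewed as a cube, is $k$-cartesian if and only if the cube of homotopy fibres over each point of the initial space of $Y$ is $k$-cartesian \cite[\S1]{G}. A $0$-cube is $k$-cartesian when it is $(k-1)$-connected. We need three further results.

\begin{theorem}[{\cite[Theorem A]{GK}}]\label{GK}
Let $N$ be an $m$-manifold, $m\ge4$. Let $Q_1,\dots,Q_r\subset N$, $r\ge1$, be disjoint compact submanifolds of handle dimensions $q_i$ relative to $Q_i\cap\partial N$. Let $P$ have handle dimension $p_0$ relative to a part of its boundary, which is embedded in $\partial N$ away from the $Q_i$. Then the $r$-cube $T\mapsto\Emb(P,N\setminus\bigcup_{i\in T}Q_i)$, of embeddings fixed on that part, is $\big(1-p_0+\sum_i(m-q_i-2)\big)$-cartesian.
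\end{theorem}

\begin{theorem}[{\cite[Theorem 2.6]{G}}]\label{BM}
Let $X$ be an $S$-cube of spaces, $S\neq\emptyset$. Suppose that for each non-empty $T\subset S$ the $T$-face containing the terminal vertex is $k(T)$-cartesian, and that $k(T')\le k(T)$ for $T'\subset T$. Then $X$ is $\big(|S|-1+\min\sum_\alpha k(T_\alpha)\big)$-cocartesian, the minimum being over partitions $\{T_\alpha\}$ of $S$.
\end{theorem}

\begin{proposition}[{\cite[\S2]{GRW}}]\label{full}
Let $Y$ be a full subcomplex of a simplicial complex $X$. If $Y\cap\Lk(\sigma)$ is $(j-l-1)$-connected for every $l$-simplex $\sigma$ of $X$, then $|Y|\to|X|$ is $j$-connected.
\end{proposition}

\section{The Algebraic Invariants}

Until Section \ref{sec:pone} we assume $2\le p<q$. Throughout, $N$ denotes a compact, oriented, simply connected $m$-manifold with non-empty boundary.

\subsection{Handles}
Decompose the spheres into hemispheres and take $W=S^p\times S^q\setminus\Int(D^p_-\times D^q_-)$. Then $W=H\cup h$, where $H=S^p\times D^q_+$ and $h=D^p_+\times D^q_-$. We regard $h$ as a thickened proper $p$-disc. We also embed $H$ in the standard way in an $m$-disc $D=H\cup h'$, where $h'$ is a thickened proper $(q-1)$-disc. Fix a small half-disc $O\subset H$ disjoint from $h$ and $h'$, and form all boundary connected sums along its flat face. We obtain inclusions
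\[
N\natural O\subset N\natural H\subset N\natural W,\qquad N\natural H\subset N\natural D .
\]
Both $N\natural O$ and $N\natural D$ are $N$ with an enlarged collar.

Let $\pi(N)$ be the $p$-th homotopy group of the oriented frame bundle of $N$. It is finitely generated and natural for oriented codimension zero embeddings. Base points play no role. Let $a$ generate the kernel of $\pi(H)\to\pi(D)$. Since $W$ is parallelizable, the relative Hurewicz theorem gives
\[
\pi(N\natural H)=\pi(N\natural W)=\pi(N)\oplus\Z a .
\]
An oriented $q$-sphere $y\subset N$ defines an intersection number $\lambda(-,y):\pi(N)\to\Z$. The sphere $\{pt\}\times S^q\subset W$ defines a functional $b$ with $b(a)=1$ and $b(\pi(N))=0$.

Two discs $f,f'$ with the same boundary have a difference class $d(f',f)$ in the homotopy of the ambient manifold. For thickened $p$-discs we take it in $\pi$. The class $a$ is represented by the core of $h$ together with a disc in the boundary, so
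\[
d(\psi h,h)=\psi_*a-a\qquad\text{for }\psi\in\Diff(N\natural W).
\]

Let $\epsilon:W\to W$ reflect both factors, preserving the hemispheres. We centre $O$ at a fixed point and isotope $\epsilon$ near it to be the identity on $O$. Then $\epsilon$ preserves $H$, and $\epsilon|_H$ extends over $D$, so $\epsilon_*a=-a$. As $\epsilon|_{\partial W}$ is isotopic to the identity, $\epsilon$ is isotopic relative to $O$ to some $\epsilon'\in\Diff(W)$.

\begin{lemma}\label{discs}
\begin{enumerate}
\item[(i)] Proper embeddings $D^p\to N$ that are homotopic relative to the boundary are isotopic relative to the boundary.
\item[(ii)] In any oriented $m$-manifold, finitely many given classes in $\pi$ are the images of $a$ under disjoint embeddings of $H$.
\item[(iii)] Let $h_1$ be an embedding of $h$ in $N\natural W$ with the standard boundary values and $d(h_1,h)=0$. Then $h_1=\psi h$ for some $\psi\in\Diff(N\natural W)$ acting trivially on $\pi(N\natural W)$.
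\end{enumerate}
\end{lemma}

\begin{proof}
(i) A homotopy gives a map $D^{p+1}\to N\times I$, where $p+1\ge3$ and $m+1\ge2(p+1)$. By Whitney's method \cite{Wh} it can be deformed to a concordance. The codimension is $q\ge3$, so concordance implies isotopy \cite{Hu}.

(ii) This is immersion theory and general position, as $2p<m$.

(iii) By (i) we may assume that $h_1$ is $h$ reframed by a map $\theta:(D^p_+,\partial)\to (SO(q),1)$. Let $\psi(x,w)=(x,\theta(x)w)$ on $D^p_+\times S^q$, and extend by the identity. Then $\psi h=h_1$ and $\psi$ fixes $\pi(N)$. It fixes $a$ because $d(h_1,h)=0$.
\end{proof}

\subsection{Barbells}
The following construction is that of \cite{BG}.

\begin{lemma}\label{barbell}
Let $\alpha+\beta=m$ with $\alpha,\beta\ge2$. Put $\mathcal B=(S^\alpha\times D^\beta)\natural(D^\alpha\times S^\beta)$ and let $C=D^\alpha\times\{pt\}$ be a fibre of the second summand. There is $\phi\in\Diff(\mathcal B)$ with $d(\phi C,C)\in\pm[S^\alpha]+\pi_\alpha(S^\beta)$. If $\alpha=p$, the difference class in $\pi(\mathcal B)$ is $\pm a$.
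\end{lemma}

\begin{proof}
The manifold $\mathcal B$ is the complement of two unknotted discs in a ball in $\R^{\alpha-1}\times\R^{\beta-1}\times\R^2$. The first lies in $0\times\R^{\beta-1}\times0$. The second is the graph of a function $u:\R^{\alpha-1}\to\R^2$ with $u(0)\ne0$. Vary $u$ near $0$ so that $u(0)$ circles the origin once. This gives a loop of framed embeddings of the second disc in the complement $S^\alpha\times D^\beta$ of the first. The loop is contractible in the ball, and its trace links the first disc once. Let $\phi$ be obtained by isotopy extension.

The disc $C$ spans the second disc. So after the second disc is filled in, $d(\phi C,C)$ becomes the trace of the loop, up to sign. Filling it in has kernel $\pi_\alpha(S^\beta)$ on $\pi_\alpha$, and is an isomorphism on $\pi$ when $\alpha=p$.
\end{proof}

We often extend a diffeomorphism $\phi$ of an embedded boundary connected sum of thickened spheres by the identity. If a sphere or disc $f$ meets this submanifold only in fibre discs $C_\nu$, then
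\begin{equation}\label{implant}
d(\phi f,f)=\sum_\nu\pm\, d(\phi C_\nu,C_\nu),
\end{equation}
where the signs are those of the intersections of $f$ with the core spheres.

\begin{corollary}\label{transvection}
Let $y\subset N$ be an embedded $q$-sphere with trivial normal bundle, and let $u\in\pi(N)$ come from $\pi(N\setminus y)$. Then $x\mapsto x+\lambda(x,y)u$ is induced by an element of $\Diff(N)$.
\end{corollary}

\begin{proof}
Represent $\pm u$ by a copy of $H$ disjoint from $y$, and join it by a tube to a neighbourhood of $y$. This embeds $\mathcal B$ with $\alpha=p$. A generic $p$-sphere misses $H$ and the tube, so \eqref{implant} applies.
\end{proof}

\subsection{The Pairing Associated to a Manifold}
Fix a simply connected $M_0$ with non-empty boundary. For a finite set $T$ of positive integers, let $M_T=M_0\natural W^T$ be obtained by attaching one copy of $W$ for each $i\in T$, along disjoint discs in one boundary component. Write $M_g=M_{\{1,\dots,g\}}$. The $i$-th copy carries classes $a_i$ and $b_i$.

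Call an embedded $q$-sphere \emph{good} if it has trivial normal bundle and simply connected complement. The standard $q$-spheres are good. Let $V_0\le\Hom(\pi(M_0),\Z)$ be generated by the restrictions of $\lambda(-,y)$, for all good $y\subset M_g$ and all $g$. Define
\[
U_T=\pi(M_T)=\pi(M_0)\oplus\Z\langle a_i\rangle_{i\in T},\qquad V_T=V_0\oplus\Z\langle b_i\rangle_{i\in T}\le\Hom(U_T,\Z).
\]
Let $P_T$ be the evaluation pairing of $U_T$ with $V_T$. The group $V_T$ is generated by the restrictions of $\lambda(-,y)$ for good spheres $y$ in all $M_{T'}$ with $T'\supset T$. Hence $\Diff(M_T)$ acts on $P_T$. A \emph{hyperbolic pair} is a pair $(u,v)\in U_T\times V_T$ with $v(u)=1$.

\begin{proposition}\label{trans}
If $g\ge2$, then $\Diff(M_g)$ acts transitively on hyperbolic pairs.
\end{proposition}

\begin{proof}
By Corollary \ref{transvection}, the following automorphisms of $\pi(M_g)$ are induced by diffeomorphisms: the maps $x\mapsto x+b_i(x)u_0$ with $u_0\in\pi(M_0)$, and the elementary matrices in the $a_i$. The latter generate $SL_g(\Z)$.

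We claim that $x\mapsto x+v_0(x)a_i$ is also induced, for every $v_0\in V_0$. It suffices to treat $g=i=2$ and a generator $v_0$, coming from a good sphere $y\subset M_{g'}$. After applying an element of $SL_{g'}(\Z)$ we have $\lambda(-,y)=v_0+\beta b_1$ for some $\beta\in\Z$. The Whitney trick \cite[Theorem 6.6]{Mi} moves $y$ off $h_2,\dots,h_{g'}$. It applies even for $p=2$, because the complement of $y$ is simply connected. Now $y$ lies in $M_1\natural H^{g'-1}\subset M_1\natural D^{g'-1}\cong M_1$, where $D^{g'-1}$ means $g'-1$ copies of $D$. Corollary \ref{transvection} then realizes $x\mapsto x+(v_0+\beta b_1)(x)a_2$ on $M_2$. Composing with an elementary matrix proves the claim.

Let $(u,v)$ be a hyperbolic pair, with $u=u_0+\sum\alpha_ia_i$, and let $v_0$ be the $V_0$-component of $v$. The vector $(\alpha_1,\dots,\alpha_g,v_0(u_0))$ is unimodular. As $\Z$ has stable rank $2$, there are integers $t_i$ such that $(\alpha_i+t_iv_0(u_0))_{i\le g}$ is unimodular. Using the claim and $SL_g(\Z)$ we arrange $u=u_0+a_g$, and then $u=a_g$. Now $v=b_g+v'$ with $v'(a_g)=0$. The automorphism $x\mapsto x+v'(x)a_g$ is induced by a diffeomorphism and takes $(a_g,v)$ to $(a_g,b_g)$.
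\end{proof}

\begin{proposition}\label{descent}
Let $\psi\in\Diff(N\natural W^T)$ fix $a_i$ and $b_i$ for all $i\in T$. Then some element of $\Diff(N)$ induces the same automorphism of $\pi(N\natural W^T)$ as $\psi$.
\end{proposition}

\begin{proof}
By induction we may assume $|T|=1$. By Lemma \ref{discs}(iii) we may assume that $\psi$ fixes $h$, so that $\psi\in\Diff(N\natural H)$. It preserves $\pi(N)=\ker b$. Its extension to $N\natural D\cong N$ induces the same automorphism of $\pi(N)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cancel}]
Write $M=M_1$ and let $\varphi:M'\natural W\to M_2$ be a diffeomorphism relative to the boundary. It takes the standard $q$-sphere of $W$ to a good sphere, so it takes $(a,b)$ to a hyperbolic pair. By Proposition \ref{trans} we may assume $\varphi_*a=a_2$. By Lemma \ref{discs}(iii) we may then assume $\varphi h=h_2$. Thus $M'\natural H\cong M\natural H$ relative to the boundary. Now attach $h'$ to both sides.
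\end{proof}

\section{High Connectivity of $L_I(P)$}\label{sec:L}

Let $P=(U,V,\lambda)$ be an integer-valued bilinear pairing of finitely generated abelian groups. Its \emph{rank} is the minimum, over all primes $\ell$, of the rank of $\lambda\otimes\F_\ell$. By the Smith normal form, a pairing of positive rank has a hyperbolic pair, that is, a pair with $\lambda(u,v)=1$. Such a pair splits off orthogonally, and its complement has rank one less. Replacing $U$ or $V$ by the kernel of a homomorphism to $\Z$ lowers the rank by at most one.

For a finite set $I$ of \emph{labels}, let $L_I(P)$ be the following simplicial complex. A vertex is a triple $(i,u,v)$ with $i\in I$ and $\lambda(u,v)=1$. Vertices span a simplex if their labels are distinct and any two of them satisfy $\lambda(u,v')=\lambda(u',v)=0$. Define $L^\pm_I(P)$ in the same way, but identifying $(i,u,v)$ with $(i,-u,-v)$.

\begin{proposition}\label{Lconn}
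If $|I|\ge n$ and $P$ has rank at least $n$, then $L_I(P)$ and $L_I^\pm(P)$ are $\lfloor\frac{n-3}2\rfloor$-connected.
\end{proposition}

\begin{proof}
The argument is the same for both complexes. For $n\le2$ it asserts at most that they are non-empty. Let $n\ge3$ and $j=\lfloor\frac{n-3}2\rfloor$. Choose a vertex $(i,u,v)$ and let $P'=(U',V')$ be its orthogonal complement. Put $I'=I\setminus\{i\}$ and $P''=(U'\oplus\Z u,V')=(U,\ker\lambda(u,-))$. Consider the inclusions of full subcomplexes
\[
L_{I'}(P')\subset L_{I'}(P'')\subset L_{I'}(P)\subset L_I(P).
\]
Let $Y\subset X$ be one of the three, and $\sigma$ an $l$-simplex of $X$. Then $Y\cap\Lk(\sigma)$ is a complex of the same kind, with at least $n-l-2$ labels. Its pairing is, respectively:
\begin{itemize}
\item the complement in $P'$ of the projection of $\sigma$ to $P'$;
\item the complement $\sigma^\perp$ in $P$, cut down by the functional $\lambda(u,-)$;
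\item the complement $\sigma^\perp$ in $P$.
\end{itemize}
Each has rank at least $n-l-2$. By induction $Y\cap\Lk(\sigma)$ is $\lfloor\frac{n-l-5}2\rfloor$-connected, hence $(j-l-1)$-connected. By Proposition \ref{full} the composite inclusion is $j$-connected. It is also null-homotopic, since $L_{I'}(P')$ lies in the link of $(i,u,v)$. So $L_I(P)$ is $j$-connected.
\end{proof}

\section{High Connectivity of Cubes of Diffeomorphism Groups}\label{sec:local}

Fix $N$ and a finite set $S$ indexing disjoint discs in $\partial N$. Given \emph{pieces} $X_i\in\{O,D,H,H\natural H,W\}$ for $i\in S$, attach $X_i$ along the $i$-th disc. Let $G(X)$ be the group of those diffeomorphisms of the result, relative to the boundary, that preserve $\pi(N)$ and fix the classes $a$ of all copies of $H$ and $W$.

This group is functorial for the inclusions $O\subset H\subset W$. It is also functorial for every embedding between the pieces $O,D,H,H\natural H$ that is the identity on $O$. Indeed, the source has a spine of dimension at most $p$, so the classes $a$ of the target can be represented away from it. Isotopic embeddings induce homotopic homomorphisms, naturally in the other pieces.

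Each $G(X)$ acts on $\pi(N)$, compatibly with these maps. Let $\mathcal A$ be a module over a subgroup of $\Aut\pi(N)$, and take all chains in this section with coefficients in $\mathcal A$. A module is a direct summand of the restriction of its induced module. So we may assume that $\mathcal A$ is a module over all of $\Aut\pi(N)$.

For a decomposition $S=A\sqcup B$, let $\mathcal C_{A,B}$ be the total cofibre of the cube $C_*(BG(X))$ whose edges are $O\subset H$ in the directions $i\in A$ and $H\subset W$ in the directions $i\in B$.

\begin{proposition}\label{mixed}
$\mathcal C_{A,B}\ge |A|/c+|B|$.
\end{proposition}

\begin{proof}
We may assume $S\ne\emptyset$. Let $\mathcal X$ be the cube of spaces $BG(X)$ with edges $H\subset D$ in the directions of $A$ and $H\subset W$ in the directions of $B$. The composite $O\subset H\subset D$ induces an equivalence, so $\Tot C_*(\mathcal X)\simeq\mathcal C_{A,B}[|A|]$. We will prove:
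\begin{equation}\label{faces}
\text{the face of $\mathcal X$ at the terminal vertex in directions $A'\sqcup B'$ is $\lceil|A'|/c\rceil$-cartesian.}
\end{equation}
Here $A'\subset A$ and $B'\subset B$ are not both empty. Theorem \ref{BM} then shows that $\mathcal X$ is $(|A|+|B|-1+\lceil|A|/c\rceil)$-cocartesian, which gives the proposition.

Let $N_1$ be the manifold at the terminal vertex. The manifolds in the face are obtained from $N_1$ by deleting some of the $h'_i$, $i\in A'$, and some of the $h_i$, $i\in B'$. In Theorem \ref{GK}, each $h_i'$ contributes $m-(q-1)-2=p-1$ to the sum, and each $h_i$ contributes $q-2$.

\smallskip
\emph{Case 1: $B'=\emptyset$.} Put $t=|A'|$. The face is a cube of connected spaces whose edges have compatible homotopy sections, given by $O\subset H$. Taking fibres in one direction gives a cube with the same properties. So the total fibre is connected, and it suffices to compute its connectivity. Its $k$-th homotopy group is the intersection of the kernels, on $\pi_k$, of the $t$ edges leaving the initial vertex. In particular the face is $1$-cartesian, which settles $t\le c$.

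The same description applies when each $G(X)$ is replaced by the full group $\Diff$. Since $G(X)$ is a union of components of that group, the homotopy groups of our total fibre inject into those of the new one. To compute the latter, choose $i\in A'$ and take fibres in direction $i$. By isotopy extension, these are unions of components of the spaces of embeddings of $h_i'$ in $N_1$ minus some of the other $h'_j$. By Theorem \ref{GK} the homotopy groups vanish in degrees less than
\[
1-(q-1)+(t-1)(p-1)=t(p-1)-m+3 .
\]
For $t>c$ this number is at least $t-c+1\ge\lceil t/c\rceil$, because $(c+1)(p-1)\ge m-1$.

\smallskip
\emph{Case 2: $B'\ne\emptyset$.} Choose $j\in B'$ and take fibres in direction $j$; the base spaces are connected. For a manifold $N_2$ of the face containing $h_j$, let $Z(N_2)=\Emb(h_j,N_2)$. Let $Z^0(N_2)$ be the union of the components on which $d(-,h_j)=0$. By Lemma \ref{discs}(iii), the cube of fibres is $Z^0$.

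If $A'=\emptyset$ and $B'=\{j\}$, then $Z^0$ is a single non-empty space, so it is $0$-cartesian.

If $A'=\{i\}$ and $B'=\{j\}$, we must show that $Z^0(N_1\setminus h_i')\to Z^0(N_1)$ is $1$-connected. This map has a homotopy section, given by placing $O$ at $i$. By Lemma \ref{discs}(i), every point of its source is isotopic to a reframing of $h_j$. Hence the section is surjective on $\pi_0$. So the map is bijective on $\pi_0$ and surjective on $\pi_1$.

In the remaining cases, Theorem \ref{GK} shows that $Z$ is $\kappa$-cartesian, where
\[
\kappa=(|A'|-1)(p-1)+(|B'|-1)(q-2).
\]
If $A'=\emptyset$ then $\kappa\ge q-p-1\ge0$. If $|A'|=1$ then $\kappa\ge q-2\ge1$. If $|A'|\ge2$ then $\kappa\ge|A'|-1\ge\lceil|A'|/2\rceil$. So $\kappa\ge\lceil|A'|/c\rceil$.

In these cases the cube $Z$ has either a direction in $B$ or two directions in $A$. Therefore $\pi$ of its initial manifold injects into the product of the groups $\pi$ at its other vertices. Over the punctured cube, $\holim Z^0$ is a union of components of $\holim Z$. By the injectivity, its preimage in the initial space of $Z$ is exactly the initial space of $Z^0$. Thus $Z^0$ is also $\kappa$-cartesian, and \eqref{faces} follows.
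\end{proof}

For $T\subset S$, let $G_T(N)$ be the group $G(X)$ with $X_i=W$ for $i\in T$ and $X_i=O$ otherwise. It is the stabilizer in $\Diff(N\natural W^T)$ of the pairs $(a_i,b_i)$, $i\in T$. Let $G^\pm_T(N)$ be the group fixing each of these pairs up to sign.

\begin{theorem}\label{local}
\begin{enumerate}
\item[(i)] $\Tot\big(T\mapsto C_*(BG_T(N))\big)\ge|S|/c$.
\item[(ii)] If $c\ge3$ and $2$ is invertible on $\mathcal A$, then $\Tot\big(T\mapsto C_*(BG^\pm_T(N))\big)\ge2|S|/c$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\mathcal C$ be the complex in (i). Factoring each edge as $O\subset H\subset W$ builds $\mathcal C$ from the complexes $\mathcal C_{A,B}$ by finitely many cofibre sequences. So (i) follows from Proposition \ref{mixed}.

For (ii), conjugation by $\epsilon$ in the $i$-th piece gives commuting automorphisms $\epsilon_i$ of all these complexes and cofibre sequences. Put $e=\prod_{i\in S}(1+\epsilon_i)$. We claim that
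\begin{equation}\label{ezero}
e=0\ \text{ on }H_k(\mathcal C_{A,B})\quad\text{for }k<2|A|/c+|B| .
\end{equation}

As $c\ge3$, either $q\ge p+2$ or $(p,q)=(2,3)$. In both cases $\pi_p(SO(q))\to\pi_p(SO(m))$ is injective. By Lemma \ref{discs}(i), an embedding $H\to H$ fixing $O$ is therefore determined up to isotopy by the image of $a$. Choose embeddings $z:H\to H$, $\delta:H\to H\natural H$ and $\nabla:H\natural H\to H$ with
\[
z_*a=0,\qquad\delta_*a=a_1+a_2,\qquad\nabla_*a_1=a,\qquad\nabla_*a_2=-a,
\]
where $z$ factors through $D$. Put $z_1=z\natural\mathrm{id}$ and $z_2=\mathrm{id}\natural z$. Comparing images of $a$ gives isotopies $\nabla\delta\simeq z\simeq\nabla z_1z_2\delta$, $\nabla z_1\delta\simeq\epsilon$ and $\nabla z_2\delta\simeq\mathrm{id}$. So any isotopy invariant functor to abelian groups satisfies
\begin{equation}\label{double}
1+\epsilon-2z=-\nabla(1-z_1)(1-z_2)\delta .
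\end{equation}

For pieces $(X_i)_{i\in A}$, let $F((X_i))$ be the $k$-th homology of the total cofibre in the directions of $B$. Since $O\subset H$ has a retraction, $H_k(\mathcal C_{A,B})$ is the quotient of $F(H,\dots,H)$ by the images of the operators $z$ in all the variables. Likewise, consider the product over all $i\in A$ of the operators $(1-z_1)(1-z_2)$ on $F(H\natural H,\dots,H\natural H)$. Its image is isomorphic to $H_k(\mathcal C_{A\sqcup A,B})$, formed with two attaching discs for each $i\in A$. This group vanishes in the range of \eqref{ezero}, by Proposition \ref{mixed}. Applying \eqref{double} in every variable $i\in A$ proves \eqref{ezero}.

It follows that $e$ is nilpotent on $H_k(\mathcal C)$ for $k<2|S|/c$. Consider the spectral sequence of the cube, whose $E^1$-page is the sum of the groups $H_*(BG_T(N))$. On such a group $\epsilon_i$ acts trivially if $i\notin T$, and as conjugation by $\epsilon_i'\in G_T^\pm(N)$ if $i\in T$. The $\epsilon'_i$ generate $G_T^\pm(N)/G_T(N)=(\Z/2)^T$. So $2^{-|S|}e$ is an idempotent of the spectral sequence. Its image maps isomorphically to the spectral sequence of the cube $G^\pm_\bullet(N)$, on the $E^1$-page and hence on all pages. On $E^\infty$ in total degree less than $2|S|/c$ this idempotent is nilpotent, hence zero.
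\end{proof}

\section{Homological Stability}

Fix $M_0$, and let $(R,\gamma)$ be as in Theorem \ref{main}. Note that $\gamma\ge2$.

\subsection{The Cube of Moduli Spaces}

\begin{theorem}\label{cube}
The total cofibre of the $n$-cube $T\mapsto C_*(\BDiff(M_T);R)$, for $T\subset I=\{1,\dots,n\}$, is $\ge n/\gamma$.
\end{theorem}

\begin{proof}
If $\gamma=c$, we use the complexes $L$ and the groups $G_T$. If $\gamma<c$, then $c\ge3$ and $R=\Z[\frac12]$, and we use $L^\pm$ and $G_T^\pm$ instead. We omit the superscript. Write $\bar T=I\setminus T$ and $\Gamma_T=\Diff(M_T)$.

Let $\sigma_T$ be the simplex $\{(i,a_i,b_i)\}_{i\in T}$ of $L_I(P_I)$. Let $\mathcal L$ be the subcomplex formed by the $\Gamma_I$-translates of $\sigma_I$ and their faces. We need two properties of $\mathcal L$.

\smallskip
(a) \emph{For $T\subset S$, the group $\Gamma_{\bar T}$ acts transitively on the simplices of $\mathcal L$ that have label set $S$ and contain $\sigma_T$.} Such a simplex is $\psi\sigma_S$ for some $\psi\in\Gamma_I$ fixing $\sigma_T$. In the $\pm$ case we correct $\psi$ by some of the $\epsilon'_i$, so that it fixes $(a_i,b_i)$ for $i\in T$. Now apply Proposition \ref{descent}.

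\smallskip
(b) \emph{Let $K_S$ be the augmented chain complex of $\Lk_{\mathcal L}(\sigma_S)$, with a simplex on $j$ vertices placed in degree $j$. Then $K_S\ge(n-|S|)/2$.} Applying Proposition \ref{trans} to one vertex at a time shows that $\mathcal L$ contains every simplex of $L_I(P_I)$ with fewer than $n$ vertices. Put $t=n-|S|$. The link is thus a subcomplex of $L_{\bar S}(P_{\bar S})$ containing its $(t-2)$-skeleton, and it is non-empty if $t\ge1$. The pairing $P_{\bar S}$ has rank at least $t$. By Proposition \ref{Lconn} the link is $\lfloor\frac{t-3}2\rfloor$-connected, which gives (b).

\smallskip
Let $Q_T$ be the complex of free $R$-modules with basis the pairs $(\sigma,\tau)$ of possibly empty simplices of $\mathcal L$ such that $\sigma_T\subset\sigma\subset\tau$. Such a pair has degree $|\tau\setminus\sigma|$, and
\[
\partial(\sigma,\tau)=\sum_{w\in\tau\setminus\sigma}\pm\big[(\sigma,\tau\setminus w)-(\sigma\cup w,\tau)\big],
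\]
with signs alternating in the order of the labels. This is the cellular chain complex of the standard cubical subdivision of the cone on $\Lk_{\mathcal L}(\sigma_T)$. Hence the augmentation $Q_T\to R$ is a $\Gamma_{\bar T}$-equivariant quasi-isomorphism. For $T'\subset T$ we have $Q_T\subset Q_{T'}$. So our cube is equivalent to the cube
\[
\bar T\longmapsto C_*(B\Gamma_{\bar T};Q_T).
\]

Filter this cube by $|\sigma|$. The associated graded splits according to the label set $S$ of $\sigma$. The $S$-summand vanishes at $\bar T$ unless $T\subset S$. When $T\subset S$, property (a) and Shapiro's lemma identify it with the chains on the classifying space of the stabilizer of $\sigma_S$ in $\Gamma_{\bar T}$, with coefficients in $K_S$. This identification is natural in $T$.

The stabilizer is $G_{S\setminus T}(M_{\bar S})$, and it acts on $K_S$ through its action on $\pi(M_{\bar S})$. Apply Theorem \ref{local} with $N=M_{\bar S}$ to each homology group of $K_S$, and use (b). The total cofibre of the $S$-summand is then
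\[
\ge\frac{|S|}\gamma+\frac{n-|S|}2\ge\frac n\gamma .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Join an embedded $W^{r(M)}$ to the chosen boundary component by a tube. This gives $M\cong M_{r(M)}$ for a simply connected $M_0$. Put $\M_n=\BDiff(M_n)$ and take coefficients in $R$. We prove by induction on $k$ that
\[
H_k(\M_n,\M_{n-1})=0\qquad\text{for }n>\gamma k .
\]
This is clear for $k=0$. Let $k\ge1$ and $n>\gamma k$, so that $n\ge3$.

Every permutation of the attaching discs is realized by an isotopy of $M_0$. It therefore gives a diffeomorphism of $M_n$ that permutes the copies of $W$ and the submanifolds $M_T$. If it preserves $M_T$, its restriction to $\partial M_T$ is isotopic to the identity. Conjugation by it is then homotopic to an inner automorphism of $\Diff(M_T)$. We obtain canonical isomorphisms $H_*(\BDiff(M_T))\cong H_*(\M_{|T|})$, under which every edge of the cube induces $s_*$.

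The spectral sequence of the cube thus has
\[
E^1_{i,j}=H_j(\M_{n-i})\otimes\Lambda^i\Z^n,\qquad d^1=s_*\otimes\partial ,
\]
where $\partial$ is the acyclic Koszul differential with $\partial e_l=1$. Permutations act on the spectral sequence, and on $E^1$ they act through $\Lambda^i\Z^n$. By Theorem \ref{cube}, $E^\infty_{i,j}=0$ for $i+j\le k$.

Let $i\ge3$ and $j=k-i+1\ge0$. Since $\gamma\ge2$, we have $n-i+1>\gamma(j+1)$. By induction, $H_j(\M_{n-i})\to H_j(\M_n)$ is bijective and $H_j(\M_{n-i-1})\to H_j(\M_n)$ is surjective. Comparison with the acyclic complex $H_j(\M_n)\otimes\Lambda^*\Z^n$ gives $E^2_{i,k-i+1}=0$. Consequently $E^2_{1,k-1}=0$, and $d^2:E^2_{2,k-1}\to E^2_{0,k}$ is surjective.

If $x\in H_{k-1}(\M_{n-1})$ has $s_*x=0$, then $x\otimes e_1$ is a $d^1$-cycle, hence a boundary. The coefficients of a boundary sum to zero, so $x=0$. Thus $s_*$ is injective on $H_{k-1}(\M_{n-1})$.

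The group $E^2_{0,k}$ is the cokernel of $s_*:H_k(\M_{n-1})\to H_k(\M_n)$, so it remains to show that $d^2=0$. Since $n-2>\gamma(k-1)$, the maps
\[
H_{k-1}(\M_{n-3})\to H_{k-1}(\M_{n-2})\to H_{k-1}(\M_{n-1})
\]
are surjective. Comparison with $H_{k-1}(\M_{n-1})\otimes\Lambda^*\Z^n$ shows that $E^2_{2,k-1}$ is generated by the classes $x_{ll'}=x\otimes e_l\wedge e_{l'}$, where $l<l'$ and $s_*x=0$. Permutations act trivially on $E^2_{0,k}$, so $d^2x_{ll'}$ is independent of $l<l'$. Finally, $x$ is in the image of $s_*$, so $x_{23}-x_{13}+x_{12}$ is a $d^1$-boundary. Hence $d^2x_{12}=0$. \qed

\section{Unstable Classes}\label{sec:unstable}

\begin{lemma}\label{whitehead}
Let $E$ be an $m$-dimensional boundary connected sum of thickened spheres. Consider an iterated Whitehead product of distinct core spheres, of dimension at most $m-2$. It is represented by an embedded sphere in $E$ with trivial normal bundle.
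\end{lemma}

\begin{proof}
For $\alpha+\beta<m$ there is a diffeomorphism
\[
(S^\alpha\times S^\beta\setminus\Int D^{\alpha+\beta})\times D^{m-\alpha-\beta}\cong(S^\alpha\times D^{m-\alpha})\natural(S^\beta\times D^{m-\beta}).
\]
The boundary sphere of the first factor has trivial normal bundle and represents the Whitehead product. Now iterate.
\end{proof}

\subsection{Proof of Theorem \ref{sharp}}
Choose $i,j\ge2$ with $i+j+t(p-1)=m$, as follows. If $\rho\ge2$, take $i=2$ and $j=\rho$, so that $i,j<p$. Otherwise take $i,j>p$, which the definition of $t$ allows. Let $M_0$ be the boundary connected sum of $k$ copies of
\[
(S^i\times D^{m-i})\natural(S^j\times D^{m-j}).
\]
Denote the core spheres of the $l$-th copy by $z_l$ and $z_l'$, and let $C_l$ be a fibre $D^{m-i}$ transverse to $z_l$. Put $V=H_p(M_n)=\Z\langle a_1,\dots,a_n\rangle$.

The manifold $M_n$ is homotopy equivalent to a wedge of spheres. So $H_*(\Omega M_n)$ is the tensor algebra on the letters $z_l,z'_l,a_r,y_r$, where $y_r$ is the $q$-sphere in the $r$-th copy of $W$. Each letter has degree one less than the dimension of its sphere. Let
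\[
\mathrm{pr}_l:H_{m-i-1}(\Omega M_n)\longrightarrow V^{\otimes t}
\]
record the coefficients of the words $a_{r_1}\cdots a_{r_t}z_l'$.

We check that $\mathrm{pr}_l$ is $\Diff(M_n)$-equivariant. The letters $z_l,z_l'$ come from the boundary and are fixed. If $i,j>p$, the $a_r$ transform linearly and no word of degree $m-i-1$ contains a letter $y_r$, so equivariance is clear.

Suppose $\rho\ge2$. A word of degree $m-i-1$ has at most $c$ letters $a$. A diffeomorphism sends $a_r$ to its image in $V$ plus words in the $z_l,z'_l$. It sends $y_r$, whose degree is less than $c(p-1)$, to a sum of words with fewer than $c$ letters $a$. In a word of degree $m-i-1$ containing $y_r$, the remaining letters have total degree $p-i<p-1$, so they are all of the form $z_l,z'_l$. Thus words with exactly $c$ letters $a$ arise only from such words, and through the linear action on $V$. This proves equivariance.

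The function $\psi\mapsto d(\psi C_l,C_l)\in\pi_{m-i}(M_n)$ is a crossed homomorphism. Composing it with the Hurewicz map of $\Omega M_n$ and with $\mathrm{pr}_l$ gives a class
\[
\chi_l\in H^1(\BDiff(M_n);V^{\otimes t}).
\]
On $\Diff(M_{n-1})$ this cocycle takes values in $\Z\langle a_1,\dots,a_{n-1}\rangle^{\otimes t}$.

Let $v_{l,1},\dots,v_{l,t}\in V$ be given for each $l$, and represent all of them by disjoint copies of $H$ in $W^n$. By Lemma \ref{whitehead}, the product $[v_{l,1},[v_{l,2},\dots,[v_{l,t},z_l']\dots]]$ is represented by a framed embedded $(m-i)$-sphere near these copies, $z'_l$, and some connecting tubes. Join it to $z_l$ to embed the barbell with $(\alpha,\beta)=(m-i,i)$. Let $\psi_l$ be the resulting diffeomorphism.

By general position, the $\psi_l$ have disjoint supports and act trivially on $V$, and the support of $\psi_l$ misses $C_{l'}$ for $l'\ne l$. Whitehead products become graded commutators in $H_*(\Omega M_n)$. So Lemma \ref{barbell} gives
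\[
\chi_l(\psi_l)=\pm v_{l,1}\otimes\dots\otimes v_{l,t},\qquad\chi_{l'}(\psi_l)=0\quad(l'\ne l).
\]
The $\psi_l$ commute, so they define a map from the $k$-torus to $\BDiff(M_n)$. On its fundamental class, $\chi_1\smile\dots\smile\chi_k$ takes the value $\pm\bigotimes_{l,\nu}v_{l,\nu}\in V^{\otimes tk}$.

For (i), take $n=tk$ and let $\omega:V^{\otimes n}\to\F_2$ be the determinant modulo $2$. For (ii), take $n=tk/2$ and let $\omega:V^{\otimes2n}\to\Q$ be the product of two determinants. In both cases $\omega$ is $GL_n(\Z)$-invariant, and it vanishes on tensors from a sublattice of rank $n-1$. So $\omega(\chi_1\smile\dots\smile\chi_k)$ restricts to zero on $\BDiff(M_{n-1})$. It is non-zero on the torus when the $v_{l,\nu}$ run through a basis once, respectively twice. Hence the class of the torus is not in the image of $s_*$, and we take $M=M_{n-1}$. \qed

\subsection{Proof of Theorem \ref{sharpW}}
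We work over $\Q$. Let $V=H_p(W^n)$, and let $\mathbb L_j(V)$ be the length $j$ part of the free graded Lie algebra on $V$, placed in degree $p-1$. Since $q-1=(c-1)(p-1)$, we have
\[
\pi_q(W^n)=\langle y_1,\dots,y_n\rangle\oplus\mathbb L_{c-1}(V).
\]
Put $\Omega=\sum_r a_r\otimes y_r$. Diffeomorphisms preserve the intersection form and the boundary class $\sum_r[a_r,y_r]$. So $\chi(\psi)=\psi_*\Omega-\Omega$ is a crossed homomorphism with values in the Schur functor
\[
\mathcal D(V)=\ker\big(V\otimes\mathbb L_{c-1}(V)\xrightarrow{[\ ,\ ]}\mathbb L_c(V)\big).
\]

Let $E$ be the boundary connected sum of $c$ copies of $H$, with fibre $q$-discs $C_1,\dots,C_c$. For $\phi\in\Diff(E)$ put $\chi_E(\phi)=\sum_ia_i\otimes d(\phi C_i,C_i)$. If $e:E\to W^n$ is an embedding, the extension of $\phi$ acts trivially on $V$. By \eqref{implant}, its value under $\chi$ is $\pm e_*\chi_E(\phi)$. In particular $\chi_E(\phi)\in\mathcal D(\Q^c)$.

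By Lemma \ref{discs}(ii), every integral linear map is induced by an embedding of $E$. The span of the $\chi_E(\phi)$ is therefore stable under integer matrices, so it is graded by multidegree. By Lemmas \ref{barbell} and \ref{whitehead}, $d(\phi C_1,C_1)$ can be any multilinear bracket in $a_2,\dots,a_c$; note that $\pi_q(S^p)$ is finite. These brackets span a space of dimension $(c-2)!$. The multilinear part of $\mathcal D(\Q^c)$ has dimension $c\,(c-2)!-(c-1)!=(c-2)!$, so all of it lies in the span. Hence the elements $e_*\chi_E(\phi)$ span $\mathcal D(V)$. Any finite number of them are realized by diffeomorphisms with disjoint supports.

Suppose that $2n=ck$ and that there is a non-zero $GL(V)$-map $\omega:\Lambda^k\mathcal D(V)\to\det(V)^{\otimes2}$. It is $GL_n(\Z)$-invariant, so it gives $\omega(\chi^k)\in H^k(\BDiff(W^n))$. This class restricts to zero on $\BDiff(W^{n-1})$, since $\omega$ vanishes on $\Lambda^k\mathcal D$ of a hyperplane. On the torus given by disjointly supported $\psi_1,\dots,\psi_k$ as above, its value is $\pm k!\,\omega(\chi(\psi_1)\wedge\dots\wedge\chi(\psi_k))$. This is non-zero for some choice. It remains to find $\omega$ for infinitely many $k$.

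Let $\mathcal D^\dagger$ be obtained from $\mathcal D$ by transposing Young diagrams. This amounts to reversing the parity of the generators. As $c$ is odd, the transpose of $\Lambda^k\circ\mathcal D$ is $\operatorname{Sym}^k\circ\mathcal D^\dagger$ \cite[I.8, Example 1]{Mac}. So $\omega$ exists exactly when $\operatorname{Sym}^k\mathcal D^\dagger(\Q^2)$ contains the representation with diagram $(n,n)$, that is, a non-zero $SL_2$-invariant.

We have $\dim\mathcal D^\dagger(\Q^2)=2l_{c-1}-l_c$. Here $l_j$ is given by Witt's formula $\frac1j\sum_{d\mid j}\mu(d)2^{j/d}$, with an extra factor $(-1)^{j+j/d}$ in the sum for odd generators. For $c=9$ the dimension is $60-56=4$. For odd $c\ge11$ it is at least
\[
\frac{2^c}{c(c-1)}-\frac{2^{(c+3)/2}}{c-1}>4 .
\]
A representation of $SL_2$ of dimension greater than $3$ has a non-constant homogeneous invariant. Its powers give the required values of $k$. \qed

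\subsection{Proof of Theorem \ref{pone}}\label{sec:pone}
Now $p=1$ and $m\ge4$. Let $M_0=\mathcal B$ with $(\alpha,\beta)=(m-2,2)$. Let $C$ be as in Lemma \ref{barbell}, and choose the base point in $\partial C$. The manifold $M_g=M_0\natural W^g$ has free fundamental group $F_g$. The group $H_{m-2}(\widetilde M_g)$ is the free $\Z[F_g]$-module on $[S^\alpha]$, together with $[S^\beta]$ if $m=4$. Diffeomorphisms act semilinearly and fix these generators, which come from the boundary. So the coefficient of $[S^\alpha]$ in $d(\psi C,C)$ is a crossed homomorphism $\Diff(M_g)\to\Z[F_g]$.

Compose it with the map $\Z[F_g]\to\Z$ that sums the coefficients of the elements lying in no proper free factor. This map is $\Aut(F_g)$-invariant. We obtain a homomorphism $\pi_0\Diff(M_g)\to\Z$ that vanishes on $\Diff(M_{g-1})$.

Finally, embed $\mathcal B$ in $M_g$ using the two core spheres of $M_0$ and a tube following the word $x_1^2\cdots x_g^2$, which lies in no proper free factor. By Lemma \ref{barbell}, the homomorphism takes the value $\pm1$ on the resulting diffeomorphism. \qed

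\end{document}
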